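\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bL}{\mathbb L}
\newcommand{\bD}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\ovN}{\overline N}
\newcommand{\e}{\varepsilon}
\newcommand{\out}{\rho^{\rm out}}

\begin{document}

\begin{center}
{\large\bf Localization in a Single Region\\ for Branching Random Walks in Random Environment}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study branching random walks on $\Z^d$ whose offspring distributions are i.i.d.\ in time and space. Hu and Yoshida showed that, if the population grows more slowly than its mean, then infinitely often some site carries a fixed fraction of it. We prove that in this phase, in every dimension, all but an arbitrarily small fraction of the population lies within a bounded distance of the most populated site. This holds in mean at every time, and almost surely on time average. Their third moment condition is relaxed to a $K\ln K$ condition, and extinction is allowed. The main step is a proof of the favorite region conjecture for directed polymers, in the sense of tightness, throughout the strong disorder phase.
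\end{abstract}

\section{Introduction}
\subsection{The model and the associated polymer}

Let $\N=\{0,1,\dots\}$, let $|x|$ be the $\ell^1$ norm on $\R^d$, and put $p(x,y)=\frac1{2d}1_{\{|x-y|=1\}}$ for $x,y\in\Z^d$. Functions $f$ on $\Z^d$ are row vectors, and $\|f\|=\sum_x|f(x)|$. We write $P[\xi]$ and $P[\xi;E]$ for expectations.

The environment is a family $q=(q_{t,x})_{(t,x)\in\N\times\Z^d}$ of probability measures on $\N$, i.i.d.\ under a law $Q$. Given $q$, the branching random walk in random environment (BRWRE) starts from one particle at the origin. The $\nu$-th particle at $(t,x)$ is replaced at time $t+1$ by $K^\nu_{t,x}$ children, all placed at a site $X^\nu_{t,x}$. Under $P^q$ these variables are independent, with laws $q_{t,x}$ and $p(x,\cdot)$. We set $P=\int Q(dq)P^q$ and $K=K^1_{0,0}$, and let $\cF_t$ be generated by the $q$'s, $K$'s and $X$'s with time index less than $t$.

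Let $N_{t,x}$ be the number of particles at $(t,x)$, let $N_t=\sum_xN_{t,x}$, and let $\cS=\{N_t\ge1\text{ for all }t\}$ be the survival event. With
\[
m_{t,x}=\sum_kkq_{t,x}(k),\qquad m=Q[m_{0,0}],
\]
the martingale $\ovN_t=N_t/m^t$ has an a.s.\ limit $\ovN_\infty$. We speak of {\it slow growth} if $\ovN_\infty=0$ a.s. The density of the population is $\rho_{t,x}=N_{t,x}/N_t$. If $x_t^*$ is the lexicographically first site where it is maximal, we put
\[
\rho_t^*=\rho_{t,x^*_t},\qquad \cR_t=\sum_x\rho_{t,x}^2,\qquad \out_t(R)=\sum_{x:\,|x-x_t^*|>R}\rho_{t,x}.
\]
These are the maximal density, the replica overlap, and the fraction of particles far from the most populated site. After extinction, they and the density are set to $0$.

Define the matrices $A_t(x,y)=m_{t,x}p(x,y)$ and $Z_{s,t}=A_s\cdots A_{t-1}$. Then $P^q[N_{t,x}]=Z_{0,t}(0,x)$, and $Z_t=\|Z_{0,t}(0,\cdot)\|$ is the partition function of a directed polymer in random environment (DPRE). The polymer measure of length $n$ with initial law $f$ is
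\[
\mu_n^f(S_0,\dots,S_n)=\frac{f(S_0)}{\|fZ_{0,n}\|}\prod_{t<n}A_t(S_t,S_{t+1}).
\]
We assume throughout that
\begin{equation}\label{H1}
m<\infty,\qquad Q[(\ln m_{0,0})^2]<\infty,\qquad Q(m_{0,0}=m)\ne1.
\end{equation}
The free energy $\Psi=\lim_t\frac1tQ[\ln Z_t]$ exists by superadditivity, and $Q[\ln m_{0,0}]\le\Psi\le\ln m$.

\subsection{Known results on growth and localization}

The link between slow growth and localization was found by Hu and Yoshida.

\begin{proposition}[\cite{HY}]\label{P.HY}
Suppose that
\begin{equation}\label{HY}
P[K^3]<\infty,\qquad Q(m_{0,0}=m)\neq1,\qquad Q(q_{0,0}(0)=0)=1.
\end{equation}
Then $\{\ovN_\infty=0\}=\{\sum_t\cR_t=\infty\}$ a.s., and on this event $\sum_{s<t}\cR_s$ is of the order of $-\ln\ovN_t$. If the growth is slow, then $\limsup_t\cR_t\ge c$ a.s.\ for a constant $c>0$.
\end{proposition}

Heil and Nakashima \cite{HN} extended the last assertion, on $\cS$, to particles which may die without children. Under further integrability conditions, Comets and Yoshida \cite{CY} identified $\Psi$ as the growth rate, and survival is possible exactly when $\Psi>0$, degenerate cases apart \cite{CY,GM}. These results leave open whether the times of localization have positive density, and where the rest of the population is.

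More is known for DPRE. Junk and Lacoin \cite{JL1,JL2} proved that {\it strong disorder}, $Z_t/m^t\to0$, implies $\Psi<\ln m$ when $m_{0,0}$ has all positive and negative moments. The {\it favorite region conjecture} says that in strong disorder the endpoint is confined, given the environment, to one region of stochastically bounded diameter. Bates and Chatterjee \cite{BC} proved that, if $\Psi<\ln m$ and $Q[m_{0,0}^2+m_{0,0}^{-2}]<\infty$, such confinement occurs along a set of times of positive density. Their limit objects may consist of several clusters infinitely far apart. To our knowledge the conjecture itself has been established only for exactly solvable models in $d=1$, such as the stationary log-gamma polymer \cite{CN} and the continuum polymer \cite{DZ}.

\subsection{The results: a single favorite region}

For BRWRE we add to \eqref{H1} the conditions
\begin{equation}\label{H2}
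P[K\ln^+K]<\infty,\qquad Q\Big[\ln\frac1{1-q_{0,0}(0)}\Big]<\infty,\qquad\Psi>0.
\end{equation}
Both \eqref{H1} and \eqref{H2} follow from \eqref{HY}. We first identify the slow growth phase.

\begin{theorem}\label{T.growth}
Suppose \eqref{H1} and \eqref{H2}. Then $P(\cS)>0$, and $\frac1t\ln N_t\to\Psi$ a.s.\ on $\cS$. If $\Psi=\ln m$, then $\ovN_\infty>0$ and $\sum_t\cR_t<\infty$ a.s.\ on $\cS$. In particular, the growth is slow if and only if $\Psi<\ln m$.
\end{theorem}

Our main result describes the population in that phase.

\begin{theorem}\label{T.main}
Suppose \eqref{H1}, \eqref{H2} and $P(\ovN_\infty=0)=1$. For every $\e>0$ there is a non-random $R<\infty$ such that
\begin{equation}\label{main}
\sup_{t\ge0}P[\out_t(R)]\le\e
\qquad\text{and}\qquad
\limsup_{T\to\infty}\frac1T\sum_{t<T}\out_t(R)\le\e\quad\text{a.s.}
\end{equation}
In particular, $\liminf_T\frac1T\sum_{t<T}\cR_t\ge c$ a.s.\ on $\cS$, for a non-random $c>0$.
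\end{theorem}

We deduce it from a theorem on DPRE. Call $(n,f)$ {\it admissible} if $n\ge1$ and $f$ is a probability on $\Z^d$ supported by at most $\exp(n^{3/4})$ sites. The usual choice $f=\delta_0$ is admissible for every $n$.

\begin{theorem}\label{T.poly}
Suppose \eqref{H1}.
\begin{description}
\item[(a)] $Z_t/m^t\to0$ a.s.\ if and only if $\Psi<\ln m$.
\item[(b)] If $\Psi<\ln m$, then for every $\e>0$ there is $L$ such that, for all admissible $(n,f)$ and $0\le s\le n-L$,
\[
Q\big[(\mu_n^f)^{\otimes2}(S_t\ne S'_t\text{ for all }t\in[s,s+L])\big]\le\e .
\]
\item[(c)] If $\Psi<\ln m$, then $\lim_{n}\sup_{a\in\R}Q(|\ln Z_n-a|\le1)=0$.
\end{description}
\end{theorem}

The three theorems are proved in sections 2, 3 and 4. We add some remarks.

\medskip\noindent{\bf 1)} Theorems \ref{T.growth} and \ref{T.main} contain Proposition \ref{P.HY}. They show moreover that in the slow growth phase $\sum_{s<t}\cR_s$ and $-\ln\ovN_t$ both grow linearly.

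\medskip\noindent{\bf 2)} Two paths which meet during $[s,s+L]$ are within distance $2L$ throughout this interval. Hence (b) shows that the laws of $|S_t-S'_t|$ under $Q[(\mu_n^{\delta_0})^{\otimes 2}]$, $0\le t\le n$, are tight. The case $t=n$ is the favorite region conjecture. Part (c) says that the fluctuations of $\ln Z_n$ diverge in strong disorder, in every dimension. Part (a) extends \cite{JL1,JL2}, for the simple random walk, to the condition \eqref{H1}.

\medskip\noindent{\bf 3)} We do not prove that the density seen from $x_t^*$ converges in law, and we have no bound on $R$ in terms of $\e$. Condition \eqref{H1} excludes sites with $m_{t,x}=0$, so for such environments we add nothing to \cite{HN}.

\medskip\noindent{\bf 4)} To prove (b), we show that two distant clusters can coexist only if the number of clusters of mass at least $e^{-r}$ grows exponentially in $r$. This step is inspired by the quasi-stationarity argument of Ruzmaikina and Aizenman \cite{RA}, and our clusters play the role of the ``copies'' of \cite{BC}. Exponential growth is excluded by Lemma \ref{L.gap}, which develops the use of rare large partition functions in \cite{JL1,JL2} by means of a counting argument in the manner of Kesten's pattern theorem. To reach all times, and not only most of them, we combine Kneser's inequality for parallel sets \cite{Kn} with a convex hull approximation in the spirit of Alexander \cite{Al}.

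\section{Proof of Theorem \ref{T.growth}}
\subsection{Lemmas}

The lemmas of this subsection use only \eqref{H1}. Positive constants $c,C$ may change from line to line, and $\ell$ always denotes a positive even integer. Let $D_t$ be the set of sites which the walk can reach from $0$ in exactly $t$ steps. We put
\[
w_{t,x}=e^{-\Psi}m_{t,x},\quad W_{s,t}=e^{-\Psi(t-s)}Z_{s,t},\quad Y_\ell=W_{0,\ell}(0,0),\quad \phi_t(v)=Q[\ln W_{0,t}(0,v)]\ \ (v\in D_t).
\]
Then $\phi_t(-v)=\phi_t(v)$ and $\phi_{s+t}(v+v')\ge\phi_s(v)+\phi_t(v')$. We call $(w_{s,x})_x$ the {\it layer} $s$. By convexity, uniformly over probabilities $\pi$ on $\Z^d$,
\begin{equation}\label{avg}
Q[U]+Q[(\ln^-U)^2]\le C\qquad\text{for }U=\sum_x\pi(x)w_{s,x}.
\end{equation}
The first lemma follows the methods of \cite{CSY,CV}.

\begin{lemma}\label{L.basic}
Let $t\ge1$, $v\in D_t$ and $0<\theta\le1$.
\begin{description}
\item[(a)] $Q[W_{0,t}(0,v)^\theta]\le\exp(\theta\phi_t(v)+C\theta^2t)$.
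\item[(b)] $-Ct\le\phi_t(v)\le0$, and $\sum_xQ[W_{0,t}(0,x)^\theta]\ge1$.
\item[(c)] $\max_{x\in D_t}\phi_t(x)\ge-Ct^{7/8}$, and $Q|\ln Y_\ell|\le C\ell^{7/8}$.
\end{description}
\end{lemma}

\begin{proof}
(a): Since $e^{\theta y}\le1+\theta y+\theta^2((y^-)^2+e^y)$, \eqref{avg} gives $Q[U^\theta]\le\exp(\theta Q[\ln U]+C\theta^2)$. With the other layers fixed, $W_{0,t}(0,v)$ is a multiple of such a $U$ in layer $s$. Reveal the layers in order. The $s$-th martingale difference $d_s$ of $\ln W_{0,t}(0,v)$ is the average over the later layers of $\ln U-Q_s[\ln U]$, where $Q_s$ integrates layer $s$. By Jensen's inequality, the expectation of $e^{\theta d_s}$ given the earlier layers is at most $e^{C\theta^2}$. This proves (a).

(b): A single path gives $\phi_t(v)\ge-Ct$. Next, $2k\phi_t(v)\le\phi_{2kt}(0)\le Q[\ln Z_{2kt}]-2kt\Psi=o(k)$, so $\phi_t(v)\le0$. The sum in (b) is submultiplicative in $t$ and is at least $\exp(\theta(Q[\ln Z_t]-t\Psi))=e^{o(t)}$. Hence it is never less than $1$.

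(c): The first bound follows from (a) and (b) with $\theta=t^{-1/8}$. It gives $\phi_\ell(0)\ge2\max\phi_{\ell/2}\ge-C\ell^{7/8}$. Finally, $Q[\ln^+Y_\ell]\le\theta^{-1}Q[Y_\ell^\theta]\le C\sqrt\ell$ with $\theta=\ell^{-1/2}$.
\end{proof}

We now introduce the exponent
\[
\kappa=\sup\{\theta\ge0:\ Q[Y_\ell^\theta]\le1\text{ for all }\ell\}.
\]
The defining inequality holds for every finite $\theta\in[0,\kappa]$, by Jensen's inequality and Fatou's lemma. Since $Y_{2t}\ge W_{0,t}(0,v)W_{t,2t}(v,0)$ and the two factors are i.i.d.,
\begin{equation}\label{mom}
Q[W_{0,t}(0,v)^\theta]\le1\qquad\text{for all $t,v$ and all finite }\theta\in(0,\kappa].
\end{equation}

\begin{lemma}\label{L.tail}
If $\kappa<\infty$ and $\e>0$, there are pairs $(u,\ell)$ with $u$ arbitrarily large, $\ell\le C_\e\ln u$, and $Q(Y_\ell\ge u)\ge u^{-\kappa-\e}$.
\end{lemma}

\begin{proof}
Let $\theta=\kappa+\e/2$, and choose $\ell_0$ and $c>0$ with $Q[Y_{\ell_0}^\theta]\ge e^{2c}$. Then $Q[Y_{j\ell_0}^\theta]\ge e^{2cj}$ for all $j$. If $Q(Y_{j\ell_0}\ge u)<u^{-\kappa-\e}$ for all $u\ge e^{cj/\theta}$, integration gives $Q[Y_{j\ell_0}^\theta]\le e^{cj}+C_\e$. This is impossible for large $j$.
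\end{proof}

\begin{lemma}\label{L.gap}
$\kappa\notin(0,1]$. Consequently, $\kappa=0$ if $\Psi<\ln m$, and $\kappa>1$ if $\Psi=\ln m$.
\end{lemma}

\begin{proof}
The second assertion follows from the first, because $Q[Y_\ell]=(me^{-\Psi})^\ell p^\ell(0,0)$.

Suppose $0<\kappa\le1$. Take $\e=\kappa/(12d)$ and $(u,\ell)$ as in Lemma \ref{L.tail}, with $u\to\infty$. Put
\[
n=\lfloor u^{2\e}\rfloor,\qquad V=(2n\ell+1)^d=u^{2d\e+o(1)},\qquad b=Q[Y_\ell^\kappa;Y_\ell\ge u]\ge u^{-\e}.
\]
The blocks $B_i=W_{(i-1)\ell,i\ell}$ are i.i.d.\ matrices. Call $B_i$ {\it marked} if $B_i(y,y)\ge u$ for some $|y|\le n\ell$, and let $G$ be the event that none of $B_1,\dots,B_n$ is marked. By \eqref{mom}, $Q(G^c)\le nVu^{-\kappa}\le(2V)^{-2}$ for large $u$. By Lemma \ref{L.basic}(b), there is $v$ such that $W=W_{0,n\ell}(0,v)$ satisfies $Q[W^{\kappa/2}]\ge1/V$. Schwarz's inequality and \eqref{mom} give $1/V\le Q[W^\kappa;G]^{1/2}+Q(G^c)^{1/2}$, so that
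\begin{equation}\label{G}
Q[W^\kappa;G]\ge(2V)^{-2}.
\end{equation}

We now insert $k=4d+1$ marked blocks. For $I\subset\{1,\dots,n+k\}$ with $k$ elements, let $E_I$ be the event that, among the first $n+k$ blocks, exactly those with index in $I$ are marked. Define $W'$ and $G'$ like $W$ and $G$, using the $n$ blocks outside $I$. Expanding the matrix product $W'$ and normalizing gives a probability $\pi$ on sequences $y=(y_0,\dots,y_n)$ with $y_0=0$, $y_n=v$ and $|y_r|\le n\ell$. Let $r(i)$ be the number of indices outside $I$ that precede $i$, and let $\hat B_i(x)=B_i(x,x)1_{\{B_i(x,x)\ge u\}}$. Keeping only paths with zero displacement across each block in $I$, we get
\[
W_{0,(n+k)\ell}(0,v)^\kappa\ge\Big(W'\sum_y\pi(y)\prod_{i\in I}\hat B_i(y_{r(i)})\Big)^\kappa
\ge(W')^\kappa\sum_y\pi(y)\prod_{i\in I}\hat B_i(y_{r(i)})^\kappa,
\]
where the last step uses $\kappa\le1$. On $G'\setminus E_I$ the right-hand side vanishes. Integrating first over the blocks in $I$, we obtain
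\[
Q[W_{0,(n+k)\ell}(0,v)^\kappa;E_I]\ge b^kQ[W^\kappa;G].
\]
The events $E_I$ are disjoint. Thus \eqref{mom} and \eqref{G} yield
\[
1\ge\binom{n+k}{k}b^k(2V)^{-2}\ge u^{k\e-4d\e+o(1)}=u^{\e+o(1)},
\]
a contradiction.
\end{proof}

The next proof adapts the Green function method of \cite{CH,HY} and a restart argument from \cite{JL1}.

\begin{lemma}\label{L.UI}
If $\Psi=\ln m$, the martingale $Z_t/m^t$ is uniformly integrable.
\end{lemma}

\begin{proof}
Here $Q[w_{0,0}]=1$. Let $\alpha=Q[w_{0,0}^2]\in(1,\infty]$, and let $\pi_d$ be the return probability of the simple random walk. If $\alpha\le1/\pi_d$, then $d\ge3$ and the result is known. Indeed, uniform integrability holds whenever $\alpha<\alpha^*$ \cite{Bi}, for a constant $\alpha^*=\alpha^*(d)>1/\pi_d$ \cite{BS,BT}; this is also the input for \cite[Proposition 1.2.1(a)]{HY}.

So let $\alpha>1/\pi_d$. Put $r_s=p^{2s}(0,0)$. As $\sum_{s\ge1}r_s=\pi_d/(1-\pi_d)$, we may fix $t_0$ with $(\alpha-1)\sum_{s=1}^{t_0}r_s>1$. Write $f_t=W_{0,t}(0,\cdot)$, so that $\|f_t\|=Z_t/m^t$.

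We first show that $M=\sup_{t,x}f_t(x)$ is integrable. By Lemma \ref{L.gap} we can fix $\theta\in(1,\kappa)$. Let $u>1$ and $\beta=Q(\max_{t\le T,x}f_t(x)\ge u)$. Restart at the first time-space point where the level $u$ is reached, and repeat. This shows $Q(\max_{t\le jT,x}f_t(x)\ge u^j)\ge\beta^j$. By \eqref{mom}, $(\beta u^\theta)^j\le(2jT+1)^{d+1}$ for all $j$. Hence $\beta\le u^{-\theta}$ for all $T$, and $Q[M]<\infty$.

Next let $\cE(f)=\sum_{s=0}^{t_0-1}\|fp^s\|_2^2$ for $f\ge0$. It is increasing in $f$, and $\|f\|_2^2\le\cE(f)\le t_0\|f\|_2^2$. Define $\tilde f_{t+1}$ like $f_{t+1}$, but with layer $t$ truncated at $k\ge1$, and write $\tilde w=w_{0,0}\wedge k$. If $k$ is large enough,
\[
Q[\cE(\tilde f_{t+1})\mid f_0,\dots,f_t]=Q[\tilde w]^2\sum_{s=1}^{t_0}\|f_tp^s\|_2^2+{\rm var}(\tilde w)\|f_t\|_2^2\sum_{s=1}^{t_0}r_s\ge\cE(f_t)+c\|f_t\|_2^2 .
\]
Also $\cE(\tilde f_{t+1})\le\cE(f_{t+1})\wedge k^2\cE(f_t)$. Hence, before $\tau=\inf\{t:\cE(f_t)>u\}$, the process $\cE(f_t)\wedge k^2u$ has drift at least $c\|f_t\|_2^2$. With $\cE^*=\max_{t\le T}\cE(f_t)$, this gives $Q[\sum_{t<\tau\wedge T}\|f_t\|_2^2]\le CQ[\cE^*\wedge u]$ for every $u>0$. Therefore
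\[
Q\Big(\sum_{t<T}\|f_t\|_2^2>u\Big)\le Q(\cE^*>u)+\frac CuQ[\cE^*\wedge u].
\]
Integrating against $u^{-1/2}du$ gives $Q[(\sum_{t\le T}\|f_t\|_2^2)^{1/2}]\le CQ[\sqrt{\cE^*}]$.

Finally, reveal the weights one site at a time. The martingale $\|f_t\|$ then has increments $f_t(x)(w_{t,x}-1)$, and the sum over $x$ of their squares is at most $\|f_t\|_2^2+2d\|f_{t+1}\|_2^2$. Put $a_T=Q[\max_{t\le T}\|f_t\|]<\infty$. The Burkholder--Davis--Gundy inequality in $L^1$ and the bound $\cE^*\le t_0M\max_{t\le T}\|f_t\|$ give
\[
a_T\le1+CQ[\sqrt{\cE^*}]\le1+C(Q[M]a_T)^{1/2}.
\]
Thus $\sup_Ta_T<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T.growth}}

{\it The growth rate.} By Lemma \ref{L.basic}, $P[N_t^\theta]\le Q[Z_t^\theta]\le(2t+1)^de^{\theta t(\Psi+C\theta)}$ for $0<\theta\le1$. The Borel--Cantelli lemma gives
\begin{equation}\label{upper}
\limsup_t\tfrac1t\ln N_t\le\Psi\quad\text{and}\quad\limsup_t\tfrac1t\ln Z_t\le\Psi\qquad\text{a.s.}
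\end{equation}
For the lower bound we embed a branching process, as in \cite{CY}, and use the following fact \cite{SW,AK}. Consider a branching process in an i.i.d.\ environment with bounded offspring numbers, conditional mean $\eta$, and conditional probability $\eta'$ of having a child. If $\ln\eta$ has positive mean and $\ln\eta'$ is integrable, then with positive probability the process survives and grows at an exponential rate equal to the mean of $\ln\eta$.

Let $0<r<\Psi$. By Lemma \ref{L.basic}(c), $Q[\ln Z_{0,\ell}(0,0)]>r\ell$ for some $\ell$. At the times $j\ell$ keep only particles at the origin, and at most $k$ descendants of each particle kept at time $(j-1)\ell$. For this process $\eta'=P^q(N_{\ell,0}\ge1)$, and $\ln\eta'$ is integrable by \eqref{H2}, as one sees by following one closed path. Also $\eta'\le\eta=P^q[N_{\ell,0}\wedge k]\uparrow Z_{0,\ell}(0,0)$, so $Q[\ln\eta]>r\ell$ for large $k$. By Markov's inequality and the Borel--Cantelli lemma, a.s.\ $N_{t+s}\le t^2m^sN_t$ for all $s\le\ell$ and large $t$. Hence $E=\{\liminf\frac1t\ln N_t\ge r\}$ has positive probability. On $\{N_t\ge1\}$, the descendants of one particle show that $P(E|\cF_t)\ge P(E)$. By L\'evy's zero-one law, $\cS\subset E$ a.s. This proves the first assertion, and with it slow growth when $\Psi<\ln m$.

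\medskip\noindent{\it Positivity of $\ovN_\infty$.} Let $\Psi=\ln m$, so that $m>1$. By Lemma \ref{L.UI}, $h_t(x)=\lim_T\|W_{t,T}(x,\cdot)\|$ has mean one, and it is independent of $\cF_t$. Thus $M_t=m^{-t}\sum_xN_{t,x}h_t(x)$ satisfies $P[M_t|\cF_t]=\ovN_t$. Under $P^q$, $M_t$ is a martingale, and $M_{t+1}-M_t$ is the sum, over the particles at time $t$, of the centered versions of the independent variables $m^{-t-1}K^\nu_{t,x}h_{t+1}(X^\nu_{t,x})$. Split these variables according to whether $K^\nu_{t,x}\le m^{t/2}$ or not. The centered sum of the first parts has second $P^q$-moment at most $m^{-t/2}h_0(0)\max_{|y|\le t+1}h_{t+1}(y)$. By Schwarz's inequality,
\[
P|M_{t+1}-M_t|\le m^{-t/4}(2t+3)^{d/2}+2P[K;K>m^{t/2}],
\]
which is summable by \eqref{H2}. So $M_t$, and hence $\ovN_t$, is uniformly integrable, and $P(\ovN_\infty>0)>0$. L\'evy's law, used as above, gives $\ovN_\infty>0$ a.s.\ on $\cS$.

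\medskip\noindent{\it The overlap.} Revealed one site at a time, $\ovN_t$ is a nonnegative martingale with increments $d_{t,x}=m^{-t-1}\sum_{\nu\le N_{t,x}}(K^\nu_{t,x}-m)$. The squared increments of such a martingale are a.s.\ summable (Austin's theorem). Since $m_{0,0}$ is not constant, $j^{-1}\sum_{\nu\le j}K^\nu_{0,0}$ is not a.s.\ equal to $m$, either for finite $j$ or in the limit $j\to\infty$. Hence the conditional expectation of $1\wedge d_{t,x}^2$ given the past is at least $c(1\wedge(N_{t,x}/m^t)^2)$. By the conditional Borel--Cantelli lemma, $\sum_t\ovN_t^2\cR_t<\infty$ a.s. Thus $\sum_t\cR_t<\infty$ on $\{\ovN_\infty>0\}$. \qed

\section{Proof of Theorem \ref{T.main}}

In this section we assume \eqref{H1} and \eqref{H2}, and take Theorem \ref{T.poly} for granted.

\subsection{A lemma}

For large $t$ we set
\[
n_t=\lceil(\ln t)^{3/2}\rceil,\qquad t'=t-n_t,\qquad G_t=\{N_{t'}\ge e^{\Psi t/2}\},
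\]
and on $G_t$ we define $\hat\rho_t=\rho_{t'}Z_{t',t}/\|\rho_{t'}Z_{t',t}\|$. Given $\cF_{t'}$, this is the endpoint law of a polymer of length $n_t$ started from $\rho_{t'}$. The pair $(n_t,\rho_{t'})$ is admissible for large $t$, because $d\ln(2t+1)\le n_t^{3/4}$.

\begin{lemma}\label{L.compare}
There are non-random $\e_t\to0$ such that $P[\|\rho_t-\hat\rho_t\|\mid\cF_{t'}]\le\e_t$ on $G_t$.
\end{lemma}

\begin{proof}
For $t'\le s\le t$, put $g_s=N_{s,\cdot}Z_{s,t}$ and $h_s(y)=\|Z_{s,t}(y,\cdot)\|$. Then $\rho_t$ and $\hat\rho_t$ are the normalizations of $g_t$ and $g_{t'}$. Truncating the offspring numbers at $b=e^{\Psi t/10}$, we get, for neighbors $x,y$ and every $j$,
\[
P\Big|\sum_{\nu\le j}\big(K^\nu_{s,x}1_{\{X^\nu_{s,x}=y\}}-A_s(x,y)\big)\Big|\le b\sqrt j+2jP[K;K>b]\le\frac{Cj}t+tb^2 .
\]
For $s<t$, let $\mathcal H_s$ be generated by $\cF_s$ and the environment after time $s$, and let $B_s=\sum_{x,y}N_{s,x}p(x,y)h_{s+1}(y)$. Since $g_{s+1}-g_s=(N_{s+1,\cdot}-N_{s,\cdot}A_s)Z_{s+1,t}$,
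\[
P[\|g_{s+1}-g_s\|\mid\mathcal H_s]\le\frac{CB_s}t+Cte^{\Psi t/5}\sum_{|y|\le t}h_{s+1}(y).
\]
The last sum is independent of $\cF_{t'}$, with mean at most $(2t+1)^dm^{n_t}$. We claim that, on $G_t$,
\begin{align*}
P(\|g_{s+1}-g_s\|>t^{-1/2}B_s+e^{\Psi t/4}\mid\cF_{t'})&\le Ct^{-1/2},\\
P(B_s>t^{1/4}\|g_s\|\mid\cF_{t'})&\le C(\ln t)^{-2},\\
P(\|g_{t'}\|<e^{\Psi t/3}\mid\cF_{t'})&\le Cn_t/t .
\end{align*}
The first line is Markov's inequality. The second follows from \eqref{avg}, as $\|g_s\|=B_s\sum_x\pi(x)m_{s,x}$ with an $\mathcal H_s$-measurable probability $\pi$. The third holds because $Q[\ln^-\|fZ_{0,n}\|]\le Cn$ for any probability $f$.

The union of these events over $s$ has conditional probability $o(1)$. Outside it, for large $t$, we have $\|g_{s+1}-g_s\|\le t^{-1/4}(\|g_s\|+\|g_{t'}\|)$ for all $s$. By induction, $\|g_t-g_{t'}\|\le3n_tt^{-1/4}\|g_{t'}\|$, and so $\|\rho_t-\hat\rho_t\|\le6n_tt^{-1/4}$.
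\end{proof}

\subsection{Proof of Theorem \ref{T.main}}

By Theorem \ref{T.growth}, $\Psi<\ln m$. Put $\delta_t(R)=\sum_{|x-y|>R}\rho_{t,x}\rho_{t,y}$. By Lemma \ref{L.compare} and Theorem \ref{T.poly}(b), for each $\e'>0$ there is $R$ such that $P[\delta_t(R)|\cF_{t'}]\le\e'$ on $G_t$ for all large $t$.

If $N_t\ge1$ and $\delta_t(R')\le1/2$, some ball of radius $R'$ holds half of the population, so $\rho_t^*\ge\frac12(2R'+1)^{-d}$. Since $\rho_t^*\out_t(R)\le\delta_t(R)$, we always have
\[
\out_t(R)\le2\delta_t(R')+2(2R'+1)^d\delta_t(R).
\]
Choosing first $R'$ and then $R$, we obtain, for all large $t$,
\begin{equation}\label{cond}
P[\out_t(R)\mid\cF_{t'}]\le\e/2+1_{\{0<N_{t'}<e^{\Psi t/2}\}}.
\end{equation}
By Theorem \ref{T.growth} the indicator tends to $0$ a.s. Hence $P[\out_t(R)]\le\e$ for large $t$. Increasing $R$ takes care of the remaining $t$.

The variables $\zeta_t=\out_t(R)-P[\out_t(R)|\cF_{t'}]$ are bounded by $1$, and $P[\zeta_s\zeta_t]=0$ for $s\le t'$. So $T^{-1}\sum_{t<T}\zeta_t$ has second moment $O(n_T/T)$. It tends to $0$ a.s.\ along the squares, and by boundedness along all $T$. Together with \eqref{cond}, this completes the proof of \eqref{main}. The last assertion follows with $\e=1/2$, since $\cR_t\ge(2R+1)^{-d}(1-\out_t(R))^2$ on $\cS$. \qed

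\section{Proof of Theorem \ref{T.poly}}

Only \eqref{H1} is assumed here. We first show that the one-time marginals of the polymer have few small atoms, and then deduce that there is only one cluster.

\subsection{Lemmas}

Let $\bL=\{v\in\Z^d:|v|\text{ is even}\}$ and $\bD=[0,2)\times[0,1)^{d-1}$. The translates of $\bD$ by $\bL$ tile $\R^d$. The following is a stationary version of Kneser's inequality \cite{Kn}.

\begin{lemma}\label{L.Kneser}
Let $\ell\ge d+1$, and let $\psi$ be continuous and concave on $\{y\in\R^d:|y|\le\ell\}$, with $\psi(0)\ge0$. Let $(u(v))_{v\in\bL}$ be a stationary integrable field under $Q$. For $t\ge1$ put
\begin{equation}\label{U}
U(t)=Q\int_{\bD}\ \max_{v\in\bL,\ |v-x|\le t\ell}\Big\{u(v)+t\psi\Big(\frac{v-x}t\Big)\Big\}\,dx .
\end{equation}
Then $U$ is nondecreasing, and for $0<\lambda\le1$ and $1/\lambda\le a\le b$,
\[
U(\lambda b)-U(\lambda a)\ge\lambda^{d+1}(U(b)-U(a)).
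\]
\end{lemma}

\begin{proof}
The set $\mathcal C=\{(-y,h):|y|\le\ell,\ h\le\psi(y)\}\subset\R^{d+1}$ is closed and convex, and contains $0$. Its gauge $\gamma(z)=\inf\{t>0:z\in t\mathcal C\}\in[0,\infty]$ is subadditive and positively homogeneous. Put $z_v=(v,u(v))$ and $\tau(z)=\inf_v\gamma(z-z_v)$. Then $\tau(x,h)\le t$ if and only if $h$ is at most the maximum in \eqref{U}. In particular, $U$ is nondecreasing. If $\tau(z)<\infty$, the infimum is attained, by finitely many $v$; let $V(z)$ be the lexicographically first. Splitting according to $V(z)$ and using stationarity,
\begin{align*}
U(b)-U(a)&=Q\big[{\rm Leb}\{z\in\bD\times\R:a<\tau(z)\le b\}\big]\\
&=Q\big[{\rm Leb}\{z\in\R^{d+1}:V(z)=0,\ a<\tau(z)\le b\}\big].
\end{align*}
Let $V(z)=0$ and $z'=z_0+\lambda(z-z_0)$. For every $v$,
\[
\gamma(z'-z_v)\ge\gamma(z-z_v)-(1-\lambda)\tau(z)\ge\lambda\tau(z).
\]
Equality holds throughout for $v=0$, and can hold only if $v$ is a minimizer for $z$. So $V(z')=0$ and $\tau(z')=\lambda\tau(z)$. The map $z\mapsto z'$ multiplies volumes by $\lambda^{d+1}$, which proves the lemma.
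\end{proof}

Write $F(t)=Q[\ln\|fW_{0,t}\|]$. The point of the next lemma is that its bound does not depend on $n$ or $f$.

\begin{lemma}\label{L.incr}
If $(n,f)$ is admissible and $1\le r\le n$, then $F(n)-F(n-r)\le Cr^{17/18}$.
\end{lemma}

\begin{proof}
We first prove that, for all sufficiently large even $k$ with $k^{18}\le n$,
\begin{equation}\label{rec}
F(n)-F(n-k^{17})\le\frac Ck\big(F(n)-F(n-k^{18})\big)^++Ck^{16}.
\end{equation}
Put $\ell=k^{16}$, $j=k^2$, $T=j\ell$ and $J=\lfloor n/T\rfloor$. Note that $j\ell^{7/8}=\ell$.

\smallskip\noindent{\it Choice of a time interval.} For a path $S$, let
\[
v_i=S_{i\ell}-S_{(i-1)\ell},\qquad\xi_i=\ln W_{(i-1)\ell,i\ell}(S_{(i-1)\ell},S_{i\ell})-\phi_\ell(v_i).
\]
There are at most $e^{n^{3/4}}(2\ell+1)^{djJ}$ choices of $(S_{i\ell})_{0\le i\le jJ}$ with $f(S_0)>0$. For each of them the $\xi_i$ are independent. Lemma \ref{L.basic}(a) with $\theta=\ell^{-1/8}$ and Jensen's inequality give
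\[
Q\Big[\max_S\sum_{i\le jJ}\xi_i\Big]\le\theta^{-1}\big(n^{3/4}+djJ\ln(2\ell+1)\big)+C\theta n\le Cn\ell^{-1/8}\le CJ\ell .
\]
Hence there is a non-random $s\in\{0,T,\dots,(J-1)T\}$ such that the sum $\xi$ of the $j$ variables $\xi_i$ belonging to $[s,s+T]$ satisfies $Q[\mu_n^f[\xi]]\le C\ell$. Define
\[
u(v)=\ln\sum_x(fW_{0,s})(x)\,\|W_{s+T,n}(x+v,\cdot)\|,\qquad v\in\bL .
\]
This field is stationary, because the layers from time $s+T$ on can be translated separately, and $Q[u(v)]=F(n-T)$. Let $\psi$ be the least concave majorant of $\phi_\ell-\phi_\ell(0)$ on $\{|y|\le\ell\}$, the convex hull of $D_\ell$. Then $\psi(0)\ge0$, $\psi\ge-C\ell$, and $\psi\ge\phi_\ell$ on $D_\ell$. Define $U$ by \eqref{U}. Taking $v=0$ there gives
\begin{equation}\label{U1}
U(1)\ge F(n-T)-C\ell .
\end{equation}

\smallskip\noindent{\it Upper bound on $F$.} Summing over the path inside each of the $j$ blocks, we find
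\[
\|fW_{0,n}\|\,\mu_n^f[e^{-\xi}]=\sum_{v_1,\dots,v_j\in D_\ell}\exp\Big(u\Big(\sum_iv_i\Big)+\sum_i\phi_\ell(v_i)\Big).
\]
For $x\in\bD$ and $v=\sum_iv_i$, concavity gives
\[
\sum_i\phi_\ell(v_i)\le\sum_i\psi(v_i)+\psi(-x)+C\ell\le(j+1)\psi\Big(\frac{v-x}{j+1}\Big)+C\ell .
\]
The sum over $v_1,\dots,v_j$ has at most $e^{C\ell}$ terms, and $\ln\mu_n^f[e^{-\xi}]\ge-\mu_n^f[\xi]$. Therefore
\begin{equation}\label{U2}
F(n)\le U(j+1)+C\ell .
\end{equation}

\smallskip\noindent{\it Lower bound on $F$.} Let $1\le i\le j-1$ be an integer and $t=(i+1)\ell$. Replace $W_{s,s+T}$ by an independent copy $B$ of $W_{0,t}$. For $v\in D_t$, the new partition function is at least $e^{u(v)}\sum_x\pi_v(x)B(x,x+v)$, with a probability $\pi_v$ independent of $B$. Choosing $v$ as a function of $u$ and applying Jensen's inequality, we get
\[
F(n-T+t)\ge Q\big[\max_{v\in D_t}\{u(v)+\phi_t(v)\}\big].
\]
Let $x\in\bD$ and $v\in\bL$ with $|v-x|\le i\ell$. By Carath\'eodory's theorem there are $d+2$ points $y_h\in D_\ell$ and numbers $\lambda_h\ge0$ with
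\[
\sum_h\lambda_h=i,\qquad\sum_h\lambda_hy_h=v-x,\qquad i\psi\Big(\frac{v-x}i\Big)=\sum_h\lambda_h\phi_\ell(y_h)-i\phi_\ell(0).
\]
The remainder $v-\sum_h\lfloor\lambda_h\rfloor y_h$ lies in $D_{i'\ell}$, where $i'=i+1-\sum_h\lfloor\lambda_h\rfloor\le d+3$. By superadditivity and Lemma \ref{L.basic}(b),(c),
\[
\phi_t(v)\ge\sum_h\lfloor\lambda_h\rfloor\phi_\ell(y_h)-C\ell\ge i\psi\Big(\frac{v-x}i\Big)-C\ell .
\]
Consequently,
\begin{equation}\label{U3}
F(n-T+(i+1)\ell)\ge U(i)-C\ell,\qquad1\le i\le j-1 .
\end{equation}

\smallskip\noindent{\it Proof of \eqref{rec}.} Put $a=j-k-1$, $b=j+1$ and $\lambda=a/b\ge1-2/k$. For large $k$ we have $\lambda^k\ge1/16$ and $\lambda^ka\ge1$. The intervals $[\lambda^ia,\lambda^ib]$, $1\le i\le k$, are adjacent and lie in $[1,j-1]$. Applying Lemma \ref{L.Kneser} to each of them and summing,
\[
k\,16^{-d-1}\big(U(b)-U(a)\big)\le U(j-1)-U(1).
\]
By \eqref{U2} and \eqref{U3}, $U(b)-U(a)\ge F(n)-F(n-k\ell)-C\ell$. By \eqref{U1} and \eqref{U3}, the right-hand side is at most $F(n)-F(n-T)+C\ell$. This proves \eqref{rec}.

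\smallskip\noindent{\it Iteration.} By \eqref{avg}, $|F(t+1)-F(t)|\le C$, so we may assume that $r$ is large. For $t\le n$, Lemma \ref{L.basic} with $\theta=n^{-1/8}$ gives
\[
-Ct^{7/8}\le F(t)\le\theta^{-1}\big(n^{3/4}+d\ln(2t+1)\big)+C\theta t\le Cn^{7/8}.
\]
Set $\delta(r)=r^{-1}(F(n)-F(n-r))^+$. Let $k$ be the least even integer with $k^{17}\ge r$, and let $r'=k^{18}\ge r^{18/17}$. If $r'>n$, then $n\le Cr^{18/17}$, and $\delta(r)\le Cn^{7/8}/r\le Cr^{-1/18}$. If $r'\le n$, then \eqref{rec} and $k^{17}-r\le Ck^{16}$ give $\delta(r)\le C\delta(r')+Cr^{-1/18}$. Iterating until the first case occurs,
\[
\delta(r)\le\sum_{i\ge0}C^{i+1}r^{-(18/17)^i/18}\le C'r^{-1/18}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L.tight}
Suppose $\Psi<\ln m$ and $0<\theta<1$. The laws of $\sum_x\mu_n^f(S_s=x)^\theta$, for admissible $(n,f)$ and $0\le s\le n$, are tight.
\end{lemma}

\begin{proof}
Put $\pi(x)=\mu_n^f(S_s=x)$ and $\e=\theta/10$. By Lemmas \ref{L.gap} and \ref{L.tail}, we can fix $u>1$ and $\ell$ with $Q(Y_\ell\ge u)\ge u^{-\e}$. Then $Q(Y_{j\ell}\ge u^j)\ge u^{-\e j}$ for all $j$. Constants in this proof may depend on $\theta$.

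Insert an independent copy $B$ of $W_{0,j\ell}$ at time $s$, and put $H=\sum_x\pi(x)B(x,x)$. By Lemma \ref{L.incr},
\[
Q[\ln H]\le F(n+j\ell)-F(n)\le Cj^{17/18}.
\]
By convexity, $Q[\ln^-H]\le Q[\ln^-Y_{j\ell}]\le Cj^{7/8}$. Hence $Q[\ln^+H]\le Cj^{17/18}$.

Let $c_j$ be the number of $x$ with $\pi(x)\ge u^{-j/2}$. If $c_j\ge u^{2\e j}$ and $j$ is large, we can select $c_j/(4j\ell+1)^d\ge u^{\e j}$ of these sites at mutual distances greater than $2j\ell$. Their variables $B(x,x)$ are independent. With conditional probability at least $1-e^{-1}$, one of them is at least $u^j$, and then $H\ge u^{j/2}$. Thus
\[
Q(c_j\ge u^{2\e j})\le Cj^{-1/18}.
\]
Sum over $j=2^i$, $i\ge i_0$, and use that $c_j$ is nondecreasing. With probability at least $1-C2^{-i_0/18}$, we have $c_j\le u^{4\e j}$ for all $j\ge2^{i_0}$. Since $4\e<\theta/2$, on this event $\sum_x\pi(x)^\theta\le\sum_{j\ge1}c_ju^{-\theta(j-1)/2}$ is bounded by a constant depending only on $i_0$ and $\theta$.
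\end{proof}

\subsection{Proof of Theorem \ref{T.poly}}

Part (a) follows from Lemma \ref{L.UI} and the second bound in \eqref{upper}, which used only \eqref{H1}.

Part (c) follows from (b). Indeed, take $f=(\delta_0+\delta_x)/2$ with $|x|>2n$, and let $Z'_n$ be an independent copy of $Z_n$. Two replicas start from different points with probability
\[
2Q\big[Z_nZ_n'/(Z_n+Z_n')^2\big]\ge c\,Q(|\ln Z_n-a|\le1)^2 .
\]
In that case they never meet, so by (b) this probability tends to $0$.

We now prove (b). Suppose it fails for some $\e>0$. Then for every $L$ there are an admissible $(n,f)$ and an $s$, all depending on $L$, for which the probability in (b) exceeds $\e$.

\medskip\noindent{\it Step 1: a stationary limit.} Let $\sigma$ be uniform on $\{s,\dots,s+L-1\}$, independent of everything else. Given the environment, let $S^0,S^1,\dots$ be i.i.d.\ with law $\mu_n^f$. For $t\in\Z$ and $i,j\in\N$, put
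\[
e_t^{ij}=1_{\{S^i_{\sigma+t}=S^j_{\sigma+t}\}},\qquad\omega_t=w_{\sigma+t,S^0_{\sigma+t}},
\]
with $e_t^{ij}=\delta_{ij}$ and $\omega_t=1$ when $\sigma+t\notin[0,n)$. The array $\mathbf e=(e_t^{ij})$ lies in the compact space $\Xi$ of $\Z$-indexed sequences of equivalence relations on $\N$. Let $\Gamma$ be its conditional law given the environment, $\sigma$ and $S^0$. It has the following properties.
\begin{description}
\item[(1)] $\Gamma$ is invariant under finite permutations of the indices $1,2,\dots$
\item[(2)] For disjoint finite sets $A,A'\subset\N\setminus\{0\}$, the restrictions of $\mathbf e$ to $A\cup\{0\}$ and to $A'\cup\{0\}$ are independent under $\Gamma$.
\item[(3)] For $i,j\ge1$ and $t\in\Z$, $\Gamma$ is invariant under the {\it switch} which, if $e_t^{ij}=1$, exchanges the indices $i$ and $j$ at all times after $t$, and otherwise does nothing.
\end{description}
Property (3) holds because exchanging the futures of two paths at a meeting point preserves the product of their weights. All three properties are preserved by weak limits.

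For $0\le r<n$ we have $\mu_n^f(S_r=x)=\pi(x)w_{r,x}/\sum_y\pi(y)w_{r,y}$, with a probability $\pi$ independent of layer $r$. By \eqref{avg}, for $0<\delta<1$ and any Borel set $A$,
\[
Q[\mu_n^f(w_{r,S_r}\in A)]\le C(\ln\delta)^{-2}+\delta^{-1}Q[w_{0,0};w_{0,0}\in A].
\]
So the laws of $(\Gamma,\omega)$ are tight on $\mathcal P(\Xi)\times(0,\infty)^\Z$, where $\mathcal P(\Xi)$ is the space of probability measures on $\Xi$. We pass to a limit along a subsequence $L\to\infty$. Under $\bP$, let $(\Gamma,\omega)$ have the limit law, let $\mathbf e$ have conditional law $\Gamma$, and let $v$ be an independent copy of $w_{0,0}$. Since $\sigma$ was uniform, $(\Gamma,\omega,\mathbf e)$ is stationary under time shifts. Under $\bP$, the array $\mathbf e$ is exchangeable in all indices, including $0$.

Write $i\sim j$ if $e_t^{ij}=1$ for some $t$, and put $a=\Gamma(0\sim1)$. For fixed $T$, the interval $[\sigma-T,\sigma+T]$ lies in $[s,s+L]$ with probability tending to $1$. Hence $\bP(e_t^{01}=0\text{ for }|t|\le T)\ge\e$ for all $T$, and
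\begin{equation}\label{contra}
\bP(a<1)>0 .
\end{equation}
We shall derive a contradiction from this.

\medskip\noindent{\it Step 2: the clusters.} By Poincar\'e recurrence, $i\sim j$ a.s.\ implies that $e_t^{ij}=1$ for infinitely many positive and infinitely many negative $t$. For $t<t'$, switching $1$ and $2$ at time $t$ maps $\{e_t^{12}=e_{t'}^{23}=1,\ 1\not\sim3\}$ into the null event that $1$ and $3$ meet at time $t'$ but at no time $\le t$. The case $t>t'$ is symmetric, and the case $t=t'$ is trivial. So $\sim$ is a.s.\ an equivalence relation.

We use Kingman's theorem: the classes of an exchangeable partition of $\N$ have asymptotic frequencies, and, given these, the partition is obtained by assigning the indices independently to the classes with these probabilities, any missing mass producing singletons. Let $(a_c)$ be the positive frequencies of the classes of $\sim$.

For $0<\theta<1$, write $y^{\theta-1}=\sum_{k\ge0}\gamma_k(1-y)^k$, with $\gamma_k\ge0$. The function
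\[
H(\Gamma)=\sum_{k\ge0}\gamma_k\,\Gamma(e_0^{1i}=0\text{ for }2\le i\le k+1)
\]
is lower semicontinuous, and before the limit it equals $\sum_x\mu_n^f(S_\sigma=x)^\theta$. By Lemma \ref{L.tight}, $H(\Gamma)<\infty$ $\bP$-a.s. By de Finetti's theorem, $H(\Gamma)=\Gamma[\eta^{\theta-1}]$, where $\eta$ is the frequency of $\{i:e_0^{1i}=1\}$. Thus $\eta>0$ a.s. The class of $1$ has frequency at least $\eta$, so $\Gamma[\sum_ca_c^\theta]\le H(\Gamma)$ by Kingman's theorem. Hence
\begin{equation}\label{finite}
\sum_ca_c^\theta<\infty\qquad\text{for all }\theta\in(0,1),\quad\bP\text{-a.s.}
\end{equation}
By (1), (2) and the law of large numbers, the class of $0$ has frequency $a$, and $\{i:e_0^{0i}=1\}$ has frequency $\Gamma(e_0^{01}=1)$. The latter has the same law as $\eta$. So $a>0$ a.s., and
\[
\beta_t=\Gamma(e_t^{01}=1)/a\in(0,1].
\]

From now on we work under $\bP_*=\bP(\,\cdot\mid a<1)$, which is stationary because $a$ is shift invariant. For $k\ge2$ put
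\[
b_k=(1-a)^{-k}\,\Gamma(i\sim1\text{ and }i\not\sim0\text{ for }1\le i\le k).
\]
Average this event over disjoint $k$-tuples of indices, and compute the limit once by (2) and once by Kingman's theorem. This gives $b_k=\sum_{c\not\ni0}(a_c/(1-a))^k$ a.s. These power sums determine the ranked sequence, so $O_\theta=\sum_{c\not\ni0}(a_c/(1-a))^\theta$ is a function of $(b_k)$. It is finite by \eqref{finite}. By Kingman's theorem again,
\begin{equation}\label{count}
\bP[a^{\theta-1};a<1,\ O_\theta\le M]\le\bP\Big[\sum_ca_c^\theta\,1\Big\{\sum_{c'\ne c}a_{c'}^\theta\le M\Big\}\Big]\le M+1 .
\end{equation}

By the ergodic theorem, the weak limit $\mathcal J=\lim_T\frac1T\sum_{t=1}^T\delta_{(\omega_t,\beta_t)}$ exists a.s. It is the conditional law of $(\omega_0,\beta_0)$ given the shift invariant $\sigma$-field. Set
\[
I=(\mathcal J,(b_k)_{k\ge2}),\qquad\chi=\ln\frac a{1-a}.
\]
Both are shift invariant, so the law of $(\omega_0,\beta_0)$ given $(I,\chi)$ is $\mathcal J$. Together with \eqref{count}, this proves:
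\begin{description}
\item[(4)] Given $I$, the variable $\chi$ is independent of $(\omega_0,\beta_0,v)$.
\item[(5)] $\bP_*[a^{\theta-1}\mid I]<\infty$ a.s., for every $\theta\in(0,1)$.
\end{description}

\medskip\noindent{\it Step 3: resampling one weight.} Let $\omega'$ be $\omega$ with $\omega_0$ replaced by $v$, and put
\[
z=v/\omega_0,\qquad D=1+(z-1)\Gamma(e_0^{01}=1).
\]
Let $\Gamma'$ be the law on $\Xi$ whose restriction to the indices $0,\dots,k$ has density $D^{-k}\prod_{i=1}^k(1+(z-1)e_0^{0i})$ with respect to $\Gamma$. These restrictions are consistent by (1) and (2), and $\Gamma'$ depends continuously on $(\Gamma,z)$.

Before the limit, replacing the weight at $(\sigma,S^0_\sigma)$ by $v$ turns $(\Gamma,\omega)$ into $(\Gamma',\omega')$, and multiplies $\mu_n^f(S^0)$ by $z/D$. For each fixed $\sigma$ and each fixed path $S^0$, exchanging that weight with $v$ preserves the product law of the weights and $v$. Summing over paths, we obtain the identity
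\begin{equation}\label{flip}
\bP[\Phi(\Gamma,\omega,v)]=\bP[\Phi(\Gamma',\omega',\omega_0)\,z/D]
\end{equation}
at each finite $L$. It passes to the limit for bounded continuous $\Phi$ that vanish unless $(\omega_0,v)$ lies in a compact subset of $(0,\infty)^2$. Hence it holds in the limit for all measurable $\Phi\ge0$.

Primes now denote quantities computed from $(\Gamma',\omega',\omega_0)$. Put $\xi=\ln(1+(z-1)\beta_0)$. The definition of $\Gamma'$ gives
\[
a'=\frac{ae^\xi}D,\qquad1-a'=\frac{1-a}D,\qquad
\beta_t'=e^{-\xi}\Big(\beta_t+\frac{z-1}a\,\Gamma(e_0^{01}=e_t^{01}=1)\Big).
\]
In particular, $a'<1$ if and only if $a<1$, and then $\chi'=\chi+\xi$. From $z'=1/z$ and $\beta_0'=z\beta_0e^{-\xi}$ we get $\xi'=-\xi$. Also $b_k'=b_k$, since the density equals $D^{-k}$ on the event defining $b_k$.

We claim that $\mathcal J'=\mathcal J$ too. Let $\tau$ be the first time $t\ge0$ with $e_t^{12}=1$. By (2) and Step 2,
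\begin{align*}
a\,\Gamma(e_0^{01}=e_t^{01}=1)&=\Gamma(e_0^{01}=e_t^{01}=1,\ 2\sim0)=\Gamma(e_0^{01}=e_t^{01}=1,\ \tau<\infty),\\
a^2\beta_0\beta_t&=\Gamma(e_0^{01}=e_t^{02}=1)=\Gamma(e_0^{01}=e_t^{02}=1,\ \tau<\infty).
\end{align*}
For $r<t$, the switch of $1$ and $2$ at time $r$ shows that $\{\tau=r\}$ contributes equally to both lines. So the two lines differ by at most $\Gamma(t\le\tau<\infty)$, which tends to $0$. It follows that $\beta_t'-\beta_t\to0$ as $t\to\infty$. This proves the claim, and thus $I'=I$.

We conclude from \eqref{flip} that, for every measurable $\varphi\ge0$,
\begin{equation}\label{rev}
\bP_*[a^{-1}\varphi(I,\chi,-\xi)]=\bP_*[a^{-1}\varphi(I,\chi+\xi,\xi)\,ze^{-\xi}].
\end{equation}

\medskip\noindent{\it Step 4: the contradiction.} Using regular conditional laws given $I$, put
\[
G(y)=\bP_*[a^{-1};\chi\ge y\mid I],\qquad\lambda(dr)=\bP_*[ze^{-\xi};\xi\in dr\mid I].
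\]
Since $a^{-1}=1+e^{-\chi}$, the function $G$ is finite and left continuous, is not identically zero, and tends to $0$ at $+\infty$. Moreover, $G(y)\le(1+e^{-y})^\theta\,\bP_*[a^{\theta-1}|I]$. By (5), a.s.,
\begin{equation}\label{subexp}
G(y)\le e^{o(|y|)}\qquad\text{as }y\to-\infty .
\end{equation}
As $\beta_0>0$ and $v$ is independent and not constant, $\lambda$ a.s.\ charges $\R\setminus\{0\}$.

By (4) and \eqref{rev}, for almost every value of $I$ and all rational $y$, we have the equality of finite measures
\[
G(y)\,\bP_*(-\xi\in dr\mid I)=G(y-r)\,\lambda(dr).
\]
Fix a value of $I$ for which all of the above holds, and a rational $y_0$ with $G(y_0)>0$. For $\lambda$-a.e.\ $r$, we have $G(y_0)G(y-r)=G(y_0-r)G(y)$ for all rational $y$, and hence for all real $y$. So there are $r\ne0$ and $c>0$ with $G(y-r)=cG(y)$ for all $y$. Replacing $(r,c)$ by $(-r,1/c)$ if necessary, we may take $r>0$. Since $G(y_0+kr)=c^{-k}G(y_0)$ tends to $0$, we must have $c>1$. But then $G(y_0-kr)=c^kG(y_0)$ contradicts \eqref{subexp}. Thus \eqref{contra} is impossible, and (b) is proved. \qed

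\end{document}
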